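\documentclass{article}

\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{times}

\def \RR {\mathbb R}
\def \FF {\mathbb F}
\def \EE {\mathbb E}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cG {\mathcal G}
\def \srank {{\rm srank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On explicit matrices of large sign-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $p$ be an odd prime and let $N = p-1$. Consider the $N \times N$
matrix of signs that records whether $xy + x^2 y^2$, reduced modulo
$p$, is smaller than $p/2$. We prove that every real matrix with this
sign pattern has rank at least $c N^{1/2 + 1/654} / \log^2 N$, where
$c > 0$ is a universal constant. Hence there are explicit matrices whose
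sign-rank exceeds Forster's bound $\sqrt{N}$ by a power of $N$. For
explicit matrices with $m$ rows and polynomially many columns we obtain
the bound $m^{3/5 - \eps}$, for any fixed $\eps > 0$ and large $m$.
\end{abstract}

\section{Introduction}

This paper deals with the square-root barrier for the sign-rank of
explicit matrices. A sign matrix is a matrix whose entries are $\pm 1$.
We would like to represent its rows by points and its columns by
half-spaces, so that each entry tells whether the point lies in the
half-space, and we ask how many dimensions are needed.

\begin{definition}
Let $A$ be an $m \times N$ sign matrix. The ``sign-rank'' of $A$,
denoted by $\srank(A)$, is the least $r$ for which there are vectors
$u_1,\ldots,u_m$ and $v_1,\ldots,v_N$ in $\RR^r$ with
\begin{equation}
A_{ij} \, (u_i \cdot v_j) > 0 \qquad \text{for all } i, j. \label{eq_rep}
\end{equation}
\end{definition}

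Equivalently, $\srank(A)$ is the least rank of a real matrix whose
entries have the signs prescribed by $A$. Paturi and Simon \cite{PS}
showed that $\log_2 \srank(A)$ is, up to an additive constant, the
unbounded-error communication complexity of $A$. Alon, Frankl and
R\"odl \cite{AFR} proved by counting that almost all $N \times N$ sign
matrices have sign-rank at least $cN$. Their argument points to no
particular matrix, and the first polynomial bound for an explicit one
is due to Forster \cite{F}. He proved that
\begin{equation}
\srank(A) \geq \frac{\sqrt{mN}}{\| A \|}, \label{eq_forster}
\end{equation}
where $\| \cdot \|$ is the operator norm. Thus an $N \times N$ Hadamard
matrix has sign-rank at least $\sqrt{N}$.

\medskip
Every row of $A$ has length $\sqrt{N}$, so the right-hand side of
(\ref{eq_forster}) is never larger than $\sqrt{m}$. The other classical
methods, which use the VC dimension or monochromatic rectangles, give
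bounds that are at most logarithmic in the size of the matrix. We refer
to Alon, Moran and Yehudayoff \cite{AMY} and to Hatami, Hatami, Pires,
Tao and Zhao \cite{HHPTZ} for accounts of these methods and of their
limitations. As far as we know, it has remained open since Forster's
work whether an explicit $N \times N$ matrix can be shown to have
sign-rank of larger order than $\sqrt{N}$. We answer this question.

\begin{theorem}
Let $p$ be an odd prime and $N = p-1$. For $x, y \in \{1,\ldots,N\}$ set
$$ A_p(x,y) = \left\{ \begin{array}{rl}
1 & \text{if the remainder of } xy + x^2y^2 \text{ modulo } p \text{ is smaller than } p/2, \\
-1 & \text{otherwise.} \end{array} \right. $$
Then
$$ \srank(A_p) \geq c \, \frac{N^{1/2 + 1/654}}{\log^2 N}, $$
where $c > 0$ is a universal constant. \label{thm_main}
\end{theorem}

Each entry of $A_p$ is computed in time polynomial in $\log p$. Adding
rows and columns cannot decrease the sign-rank, so Bertrand's postulate
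yields examples of every size. The gain in the exponent is small, and we
do not come near the linear bound that holds for a random matrix. That
stronger problem remains open.

\medskip
Theorem \ref{thm_main} rests on a general statement. It says that
(\ref{eq_forster}) can be close to an equality only when $A$ has a small
submatrix of large norm. We write $A_{I,J}$ for the submatrix with rows
in $I$ and columns in $J$, and $\#(I)$ for the cardinality of $I$.

\begin{theorem}
Let $A$ be an $N \times N$ sign matrix. Denote $\lambda = \| A \|$ and
$D = N / \srank(A)$. Then there exist non-empty sets
$I, J \subseteq \{1,\ldots,N\}$ such that
$$ \#(I), \#(J) \leq \frac{256 \lambda^4}{D^3} \qquad \text{and} \qquad
\| A_{I,J} \| \geq \frac{D}{4}. $$ \label{thm_local}
\end{theorem}

In this notation, Forster's bound reads $D \leq \lambda$. Suppose that
$\lambda$ and $D$ are both about $\sqrt{N}$. Then Theorem \ref{thm_local}
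produces a submatrix with about $\sqrt{N}$ rows and columns whose norm is
as large as that of a constant matrix, up to a small factor. The function
$xy + x^2y^2$ was chosen because it admits no such submatrices. This is
the phenomenon behind Bourgain's two-source extractor \cite{B}.

\medskip
Our approach to Theorem \ref{thm_local} comes from Klartag's work
\cite{K} on nearly radial marginals. There, a linear map is applied to
an arbitrary non-degenerate measure so that its radial projection to the
sphere has a scalar covariance matrix. In this position the scalar
products of independent samples are under control, and the measure is
analyzed through small ensembles of vectors. For finite sets the
position goes back to Barthe \cite{Ba} and Forster \cite{F}, and it is
the basis of (\ref{eq_forster}); see also \cite{AKS, HKLM}. The proof of
(\ref{eq_forster}) uses only the sum of all the margins
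$|u_i \cdot v_j|$. We look instead at the scalar product of two columns
of margins, and use it to single out a small ensemble of rows and
columns.

\medskip
The argument runs as follows. In Section \ref{sec_pos} we put the rows in
position and form the matrix of margins. Its columns have length
$\sqrt{D}$, each of its submatrices is dominated in norm by the
corresponding submatrix of $A$, and its columns cannot be too close to
orthogonal. In Section \ref{sec_local} we observe that when $D$ is close
to $\lambda$ these columns are nearly sparse. Their correlations must
then come from a small submatrix, which proves Theorem \ref{thm_local}.
Sections \ref{sec_par} and \ref{sec_char} contain the arithmetic input,
namely bounds for the norm of $A_p$ and for the norms of its small
submatrices. The techniques in these two sections are known. In Section
\ref{sec_proof} we combine the two parts, discuss the exponent, and
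derive the following consequence.

\begin{corollary}
Let $p$ be an odd prime with $n$ binary digits. Suppose that one party
holds $x$ and another party holds $y$. Then any unbounded-error protocol
for $A_p(x,y)$ exchanges at least
$$ \left( \frac{1}{2} + \frac{1}{654} \right) n - 2 \log_2 n - C $$
bits, where $C > 0$ is a universal constant. \label{cor_comm}
\end{corollary}

Section \ref{sec_rect} treats rectangular matrices, where the gain is
much larger and no incidence geometry is needed. For example, we find
explicit matrices with $m$ rows and $O(m^2)$ columns whose sign-rank is
at least $m^{4/7}/2$.

\medskip
The symbols $c$ and $C$ denote positive universal constants, which need
not be the same in different formulae. We write $|x|$ for the Euclidean
norm of a vector $x$, and $|x|_1$ for the sum of the absolute values of
its coordinates. The field with $p$ elements is $\FF_p$, its
multiplicative group is $\FF_p^*$, and $e(z) = \exp(2 \pi i z / p)$ for
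$z \in \FF_p$.

\section{Sums of three points on a parabola}
\label{sec_par}

We will use the incidence theorem of Stevens and de Zeeuw
\cite[Theorem 3]{SZ}. Consider $k$ points and $\ell$ lines in $\FF_p^2$,
and assume that
\begin{equation}
k^{7/8} < \ell < k^{8/7} \qquad \text{and} \qquad k^{-2} \ell^{13} \leq c p^{15}.
\label{eq_range}
\end{equation}
The theorem states that the number of incidences between the points and
the lines is at most $C (k \ell)^{11/15}$.

\medskip
Let $\gamma(x) = (x, x^2) \in \FF_p^2$. For $I \subseteq \FF_p$ and
$\xi \in \FF_p^2$ denote by $R_I(\xi)$ the number of triples
$(x_1,x_2,x_3) \in I^3$ with $\gamma(x_1) + \gamma(x_2) + \gamma(x_3) = \xi$.
Set
$$ T(I) = \sum_{\xi \in \FF_p^2} R_I(\xi)^2. $$
When $p$ is odd, the sum $\gamma(x_1) + \gamma(x_2)$ determines $x_1$ and
$x_2$ up to order. Consequently,
\begin{equation}
R_I(\xi) \leq 2 \#(I) \qquad \text{and} \qquad \sum_{\xi} R_I(\xi) = \#(I)^3.
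\label{eq_trivial}
\end{equation}
Hence $T(I) \leq 2 \#(I)^4$, and we need to save a power in this bound.
The reduction to incidences is familiar from Bourgain \cite{B} and from
Bombieri and Bourgain \cite{BB}. Mansfield and Mudgal \cite{MM} study the
same quantity in depth. We prove a simple version that covers the range
of sizes we need.

\begin{lemma}
Let $p$ be an odd prime and let $I \subseteq \FF_p$ satisfy
$\#(I) \leq p^{3/5}$. Then
$$ T(I) \leq C \, \#(I)^{43/11}. $$ \label{lem_energy}
\end{lemma}

\emph{Proof:} Write $s = \#(I)$. By (\ref{eq_trivial}) we may assume that
$s$, and hence $p$, is larger than a given universal constant. For
$q = (q_1,q_2) \in \gamma(I) + \gamma(I)$ and $\xi = (\xi_1,\xi_2)$, the
point $\xi - q$ lies on the parabola $\gamma(\FF_p)$ if and only if
$$ \xi_2 - \xi_1^2 = -2 q_1 \xi_1 + q_1^2 + q_2. $$
This means that the point $\xi^* = (\xi_1, \xi_2 - \xi_1^2)$ lies on the
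line
$$ L_q = \{ (X,Y) \, ; \, Y = -2 q_1 X + q_1^2 + q_2 \}. $$
The maps $\xi \mapsto \xi^*$ and $q \mapsto L_q$ are one-to-one. There
are at most $s^2$ lines $L_q$, and we add arbitrary lines to obtain a
family of exactly $\ell = s^2$ lines. Each $q$ has at most two
representations as $\gamma(x_1) + \gamma(x_2)$. Therefore $R_I(\xi)$ is
at most twice the number of lines of the family that pass through $\xi^*$.

\medskip
Let $R_1 \geq R_2 \geq \ldots$ be the values of $R_I$ in non-increasing
order. Suppose that $s^{7/4} < k \leq s^{23/11}$. Then the first
condition in (\ref{eq_range}) holds, since $23/11 < 16/7$. The second
holds since $k^{-2} \ell^{13} \leq s^{45/2} \leq p^{27/2}$ and $p$ is
large. Apply the incidence theorem to the $k$ points $\xi^*$ that
correspond to $R_1,\ldots,R_k$. We obtain
$k R_k \leq C (k s^2)^{11/15}$, and consequently
$$ \sum_{s^{7/4} < k \leq s^{23/11}} R_k^2 \leq C s^{44/15}
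\sum_{k \leq s^{23/11}} k^{-8/15} \leq C s^{44/15 + 161/165} = C s^{43/11}. $$
The remaining terms are handled by (\ref{eq_trivial}). Those with
$k \leq s^{7/4}$ contribute at most $4 s^{15/4} \leq 4 s^{43/11}$ to
$T(I)$. For $k > s^{23/11}$ we have $R_k \leq s^3 / k \leq s^{10/11}$,
so these terms contribute at most $s^{10/11} \cdot s^3 = s^{43/11}$.
\hfill $\square$

\section{Matrices of characters}
\label{sec_char}

Fix an odd prime $p$. For $t \in \FF_p$ let $E_t$ be the matrix with
entries
$$ E_t(x,y) = e \left( t (xy + x^2y^2) \right)
= e \left( t \, \gamma(x) \cdot \gamma(y) \right) \qquad (x, y \in \FF_p^*). $$
Weil's bound (see, e.g., \cite[Chapter II]{Sch}) implies that for any
$t \neq 0$ and any character $\psi$ of the group $\FF_p^*$,
\begin{equation}
\Big| \sum_{z \in \FF_p^*} \psi(z) \, e \left( t (z + z^2) \right) \Big| \leq 2 \sqrt{p}.
\label{eq_weil}
\end{equation}
For the trivial character, the sum is a Gauss sum with one term removed.

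\begin{lemma}
For any $t \neq 0$ we have $\| E_t \| \leq 2 \sqrt{p}$. \label{lem_global}
\end{lemma}

\emph{Proof:} Substituting $z = xy$, we see that for any character $\psi$,
$$ (E_t \psi)(x) = \overline{\psi(x)} \sum_{z \in \FF_p^*} \psi(z) \, e \left( t (z + z^2) \right). $$
The characters form an orthogonal basis, and so do their conjugates. The
lemma thus follows from (\ref{eq_weil}). \hfill $\square$

\medskip
We turn to the submatrices of $E_t$. The repeated use of H\"older's
inequality in the next proof is taken from Bourgain \cite{B}.

\begin{lemma}
Let $t \neq 0$ and $1 \leq K \leq p^{3/5}$. Suppose that
$I, J \subseteq \FF_p^*$ have at most $K$ elements each. Then
$$ \| (E_t)_{I,J} \| \leq C p^{1/9} K^{76/99}. $$ \label{lem_sub}
\end{lemma}

\emph{Proof:} First, let $f$ and $g$ be complex functions of modulus at
most one on $I$ and $J$, respectively. Denote
$$ S = \sum_{x \in I} \sum_{y \in J} f(x) g(y) E_t(x,y). $$
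By H\"older's inequality,
$$ |S|^3 \leq \#(J)^2 \sum_{y \in J} \Big| \sum_{x \in I} f(x) \,
e \left( t \, \gamma(x) \cdot \gamma(y) \right) \Big|^3. $$
The cube of the inner sum equals
$\sum_{\xi} F(\xi) e(t \, \xi \cdot \gamma(y))$, for a function $F$ on
$\FF_p^2$ with $|F| \leq R_I$. Choose numbers $\omega_y$ of modulus one
that turn these cubes into their absolute values, and set
$$ h(\xi) = \sum_{y \in J} \omega_y \, e \left( t \, \xi \cdot \gamma(y) \right). $$
Then $|S|^3 \leq \#(J)^2 \sum_{\xi} R_I(\xi) |h(\xi)|$. We apply
H\"older's inequality with the weights $R_I$, whose sum is $\#(I)^3$, and
then the Cauchy--Schwarz inequality. This gives
$$ |S|^9 \leq \#(J)^6 \#(I)^6 \sum_{\xi} R_I(\xi) |h(\xi)|^3
\leq \#(J)^6 \#(I)^6 \, T(I)^{1/2} \Big( \sum_{\xi} |h(\xi)|^6 \Big)^{1/2}. $$
Now $h(\xi)^3 = \sum_{\eta} H(\eta) e(t \, \xi \cdot \eta)$ with
$|H| \leq R_J$. Since $t \neq 0$, Parseval's identity yields
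$\sum_{\xi} |h(\xi)|^6 \leq p^2 T(J)$. According to Lemma \ref{lem_energy},
\begin{equation}
|S| \leq C p^{1/9} \left( \#(I) \#(J) \right)^{\beta}
\qquad \text{for} \quad \beta = \frac{1}{9} \left( 6 + \frac{43}{22} \right) = \frac{175}{198}.
\label{eq_flat}
\end{equation}

Next, let $f$ and $g$ be arbitrary unit vectors supported on $I$ and
$J$. Order the coordinates of $f$ by decreasing modulus. For $k \geq 0$
with $2^k \leq K$, let $f_k$ be the part of $f$ that occupies the places
$2^k, \ldots, 2^{k+1} - 1$. Then $f = \sum_k f_k$. The vector $f_k$ has
at most $2^k$ non-zero coordinates, and each has modulus at most
$2^{-k/2}$. Decompose $g$ in the same way, and apply (\ref{eq_flat}) to
each pair of parts, with their supports in place of $I$ and $J$. As
$\beta > 1/2$,
$$ \Big| \sum_{x, y} f(x) g(y) E_t(x,y) \Big| \leq C p^{1/9}
\Big( \sum_{2^k \leq K} 2^{k (\beta - 1/2)} \Big)^2 \leq C p^{1/9} K^{2 \beta - 1}. $$
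It remains to note that $2 \beta - 1 = 76/99$. \hfill $\square$

\begin{corollary}
Let $A = A_p$ be the matrix from Theorem \ref{thm_main}. Then
\begin{enumerate}
\item[(a)] $\| A \| \leq C \sqrt{p} \log p$.
\item[(b)] If $1 \leq K \leq p^{3/5}$ and $\#(I), \#(J) \leq K$, then
$\| A_{I,J} \| \leq C p^{1/9} K^{76/99} \log p$.
\end{enumerate} \label{cor_norms}
\end{corollary}

\emph{Proof:} Let $\vphi: \FF_p \rightarrow \{ -1, 1 \}$ equal $1$ on
$0, 1, \ldots, (p-1)/2$ and $-1$ elsewhere. Expand
$\vphi(z) = \sum_{t=0}^{p-1} a_t e(tz)$. Then $a_0 = 1/p$, and summing a
geometric series we get
$$ |a_t| \leq \frac{2}{p \sin(\pi t / p)} \leq \frac{1}{\min \{ t, p - t \}}
\qquad (t = 1,\ldots,p-1). $$
Hence $\sum_{t \neq 0} |a_t| \leq C \log p$. We have $A = \sum_t a_t E_t$.
The matrix $a_0 E_0$ has norm at most one, and so do its submatrices. The
other terms are bounded by Lemma \ref{lem_global} in case (a), and by
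Lemma \ref{lem_sub} in case (b). \hfill $\square$

\section{Margins in isotropic position}
\label{sec_pos}

We need the following result from Klartag \cite[Corollary 5.3]{K}. Let
$\mu$ be a Borel probability measure on $\RR^r$ with $\mu(\{0\}) = 0$.
Assume that $\mu(E) < \dim(E)/r$ for every subspace $E$ other than
$\{0\}$ and $\RR^r$. Then there is an invertible linear map $P$ such that
\begin{equation}
\int_{\RR^r} \left( \frac{Px}{|Px|} \cdot \theta \right)^2 d\mu(x)
= \frac{|\theta|^2}{r} \qquad \text{for all } \theta \in \RR^r.
\label{eq_position}
\end{equation}
We use it for finite sets in general position, a case that is also
contained in \cite{Ba} and in \cite{F}.

\begin{lemma}
Let $A$ be an $m \times N$ sign matrix with $r = \srank(A) < m$. Then
there are unit vectors $u_1,\ldots,u_m$ and $v_1,\ldots,v_N$ in $\RR^r$
that satisfy (\ref{eq_rep}), and such that
\begin{equation}
\sum_{i=1}^m (u_i \cdot x)(u_i \cdot y) = \frac{m}{r} \, (x \cdot y)
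\qquad \text{for all } x, y \in \RR^r. \label{eq_iso}
\end{equation} \label{lem_position}
\end{lemma}

\emph{Proof:} Begin with any vectors in $\RR^r$ that satisfy
(\ref{eq_rep}). The inequalities are strict, so after a small
perturbation any $r$ of the $u_i$'s are linearly independent. Let
$\mu = m^{-1} \sum_i \delta_{u_i}$. A subspace $E$ with
$1 \leq \dim(E) \leq r-1$ contains at most $\dim(E)$ of the $u_i$'s, hence
$\mu(E) \leq \dim(E)/m < \dim(E)/r$. Let $P$ be as in
(\ref{eq_position}). Replace $u_i$ by $P u_i$ and $v_j$ by
$(P^{-1})^* v_j$, and then divide each vector by its length. This
preserves (\ref{eq_rep}), and (\ref{eq_iso}) follows from
(\ref{eq_position}) by polarization. \hfill $\square$

\medskip
Given vectors as in Lemma \ref{lem_position}, the ``matrix of margins'' is
the $m \times N$ matrix $W$ with the positive entries
$$ W_{ij} = |u_i \cdot v_j| = A_{ij} \, (u_i \cdot v_j). $$
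We write $w_1,\ldots,w_N \in \RR^m$ for its columns. Taking absolute
values typically destroys the low rank. The next lemma lists what
survives. Part (b) is a classical inequality of Schur for entrywise
products.

\begin{lemma}
In the setting of Lemma \ref{lem_position}, denote $D = m/r$. Then
\begin{enumerate}
\item[(a)] $|w_j|^2 = D$ for all $j$.
\item[(b)] $\| W_{I,J} \| \leq \| A_{I,J} \|$ for any set of rows $I$
and any set of columns $J$.
\item[(c)] For any set of columns $\cG$,
$$ \sum_{j, k \in \cG} (w_j \cdot w_k)^2 \geq \frac{D^2 \, \#(\cG)^2}{r}. $$
\end{enumerate} \label{lem_margins}
\end{lemma}

\emph{Proof:} Part (a) is (\ref{eq_iso}) with $x = y = v_j$. To prove (b),
denote the coordinates of $u_i$ and $v_j$ by $u_{il}$ and $v_{jl}$. For
any $a \in \RR^I$ and $b \in \RR^J$,
\begin{eqnarray*}
\sum_{i \in I, j \in J} a_i b_j W_{ij} & = &
\sum_{l=1}^r \sum_{i \in I, j \in J} A_{ij} (a_i u_{il}) (b_j v_{jl}) \\
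& \leq & \| A_{I,J} \| \sum_{l=1}^r \Big( \sum_{i \in I} a_i^2 u_{il}^2 \Big)^{1/2}
\Big( \sum_{j \in J} b_j^2 v_{jl}^2 \Big)^{1/2}
\leq \| A_{I,J} \| \, |a| \, |b|.
\end{eqnarray*}
In the last step we used the Cauchy--Schwarz inequality and the fact
that $|u_i| = |v_j| = 1$.

\medskip
For (c), the triangle inequality and (\ref{eq_iso}) show that
$$ w_j \cdot w_k \geq \Big| \sum_{i=1}^m (u_i \cdot v_j)(u_i \cdot v_k) \Big|
= D \, |v_j \cdot v_k|. $$
The symmetric $r \times r$ matrix $V = \sum_{j \in \cG} v_j \otimes v_j$
has trace $\#(\cG)$. Therefore
$$ \sum_{j,k \in \cG} (v_j \cdot v_k)^2 = Tr(V^2) \geq \frac{(Tr \, V)^2}{r}
= \frac{\#(\cG)^2}{r}, $$
and (c) follows. \hfill $\square$

\section{Locating a small submatrix}
\label{sec_local}

In this section $A$ is an $N \times N$ sign matrix with
$r = \srank(A) < N$, and $W$ is its matrix of margins. We denote
$\lambda = \| A \|$ and $D = N/r$. Lemma \ref{lem_margins}(b) gives
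$\| W \| \leq \lambda$. The coordinates of the vector $W^* w_j$ are the
scalar products of $w_j$ with all the columns of $W$. Our first step is
to find a column for which this vector is large in the Euclidean norm and
small in the $\ell_1$ norm.

\begin{lemma}
There is a column $w$ of the matrix $W$ such that
$$ |w|_1 \leq 2 \lambda, \qquad |W^* w|_1 \leq 4 \lambda^2
\qquad \text{and} \qquad |W^* w|^2 \geq D^3 / 2. $$ \label{lem_column}
\end{lemma}

\emph{Proof:} Let ${\bf 1} \in \RR^N$ be the vector of ones. Since the
entries of $W$ are positive,
$$ \sum_{j=1}^N |w_j|_1^2 = |W^* {\bf 1}|^2 \leq \lambda^2 N
\qquad \text{and} \qquad
\sum_{j=1}^N |W^* w_j|_1 = |W {\bf 1}|^2 \leq \lambda^2 N. $$
By Markov's inequality, each of the first two requirements of the lemma
fails for at most $N/4$ columns. Let $\cG$ be the set of indices $j$ for
which both hold, so that $\#(\cG) \geq N/2$. According to Lemma
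\ref{lem_margins}(c), there is $j \in \cG$ with
$$ |W^* w_j|^2 \geq \sum_{k \in \cG} (w_j \cdot w_k)^2
\geq \frac{D^2 \, \#(\cG)}{r} \geq \frac{D^3}{2}. $$
\hfill $\square$

\medskip
\emph{Proof of Theorem \ref{thm_local}:} If $\srank(A) = N$ then $D = 1$,
and any single entry of $A$ will do. Otherwise, let $w$ be the column
provided by Lemma \ref{lem_column}. We discard the small coordinates of
$w$, and then those of its image under $W^*$.

\medskip
Set $\kappa = D^3 / (16 \lambda^3)$. Let $I$ be the set of indices where
the coordinate of $w$ exceeds $\kappa$. Then
$$ \#(I) \leq \frac{|w|_1}{\kappa} \leq \frac{32 \lambda^4}{D^3}. $$
Let $w'$ agree with $w$ on $I$ and vanish elsewhere. We have
$$ |W^*(w - w')|^2 \leq \lambda^2 |w - w'|^2 \leq \lambda^2 \kappa |w|_1
\leq \frac{D^3}{8}. $$
Denote $g = W^* w'$. By the triangle inequality,
\begin{equation}
|g| \geq \sqrt{D^3/2} - \sqrt{D^3/8} = \sqrt{D^3/8}. \label{eq_g}
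\end{equation}
The coordinates of $g$ are non-negative, and they do not exceed those of
$W^* w$. Hence $|g|_1 \leq 4 \lambda^2$.

\medskip
Next, set $\tau = D^3 / (64 \lambda^2)$ and $J = \{ k \, ; \, g_k > \tau \}$.
Then
$$ \#(J) \leq \frac{|g|_1}{\tau} \leq \frac{256 \lambda^4}{D^3}
\qquad \text{and} \qquad
\sum_{k \not\in J} g_k^2 \leq \tau |g|_1 \leq \frac{D^3}{16}. $$
From (\ref{eq_g}) we deduce that $\sum_{k \in J} g_k^2 \geq D^3/16$. In
particular, $I$ and $J$ are non-empty. The restriction of $g$ to $J$ is
the image under $(W_{I,J})^*$ of the restriction of $w$ to $I$. Parts (a)
and (b) of Lemma \ref{lem_margins} therefore yield
$$ \frac{D^3}{16} \leq \| W_{I,J} \|^2 |w|^2 \leq \| A_{I,J} \|^2 D. $$
Thus $\| A_{I,J} \| \geq D/4$, as required. \hfill $\square$

\section{Conclusion of the proof and comments}
\label{sec_proof}

\emph{Proof of Theorem \ref{thm_main}:} Apply Theorem \ref{thm_local} to
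$A = A_p$, and denote $K = 256 \lambda^4 / D^3$. The sets $I$ and $J$ are
non-empty, so $K \geq 1$. By Corollary \ref{cor_norms}(a),
\begin{equation}
K \leq C \, \frac{p^2 \log^4 p}{D^3}. \label{eq_K}
\end{equation}
We claim that
\begin{equation}
D \leq C p^{163/327} \log^2 p. \label{eq_D}
\end{equation}
If $K > p^{3/5}$ then (\ref{eq_K}) gives $D \leq C p^{7/15} \log^{4/3} p$.
This implies (\ref{eq_D}), since $7/15 < 163/327$. If $K \leq p^{3/5}$
then Corollary \ref{cor_norms}(b) applies, and
$$ \frac{D}{4} \leq \| A_{I,J} \| \leq C p^{1/9}
\left( \frac{p^2 \log^4 p}{D^3} \right)^{76/99} \log p. $$
Raising to the power $99$ and rearranging, we find that
$D^{327} \leq C p^{163} \log^{403} p$. So (\ref{eq_D}) holds in this case
too. Finally,
$$ \srank(A_p) = \frac{N}{D} \geq c \, \frac{N^{164/327}}{\log^2 N}, $$
and $164/327 = 1/2 + 1/654$. \hfill $\square$

\medskip
\emph{Proof of Corollary \ref{cor_comm}:} By Paturi and Simon \cite{PS},
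any unbounded-error protocol for a sign matrix $A$ exchanges at least
$\log_2 \srank(A) - C$ bits. Since $2^{n-1} \leq p - 1 < 2^n$, the
corollary follows from Theorem \ref{thm_main}. \hfill $\square$

\medskip
{\it Remarks.}

\begin{enumerate}

\item We have not tried to optimize the exponent. Suppose that Lemma
\ref{lem_energy} holds with $4 - \delta$ in place of $43/11$, for some
$0 < \delta \leq 1$. Then (\ref{eq_flat}) holds with
$\beta = (16 - \delta)/18$, and the same computation gives the exponent
$$ \frac{1}{2} + \frac{\delta}{60 - 6 \delta} $$
in Theorem \ref{thm_main}. We used $\delta = 1/11$. The value
$\delta = 1/2$, which corresponds to an incidence bound of
Szemer\'edi--Trotter strength, gives $1/2 + 1/114$.

\item Theorem \ref{thm_local} applies to any family of matrices with
$\| A \| \leq N^{1/2 + o(1)}$. Suppose that all submatrices with at most
$N^{1/2 + \delta}$ rows and columns have norm at most $N^{1/2 - \delta'}$.
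Then the theorem yields
$$ \srank(A) \geq N^{1/2 + \min \{ \delta/3, \, \delta' \} - o(1)}. $$
This hypothesis is of the kind that arises for two-source extractors
\cite{B} and for restricted isometries \cite{BDFKK}, where explicit
constructions face their own square-root barrier. If every
$K \times K$ submatrix has norm at most $\sqrt{K} N^{o(1)}$, for all $K$,
then we get $\srank(A) \geq N^{3/5 - o(1)}$. We do not know an explicit
square matrix with the latter property.

\item Our argument does not improve Forster's bound for the
Walsh--Hadamard matrix. When $N$ is a power of four, this matrix contains
a $\sqrt{N} \times \sqrt{N}$ submatrix of ones. The conclusion of Theorem
\ref{thm_local} is then consistent with $D = \lambda = \sqrt{N}$.

\end{enumerate}

\section{Rectangular matrices}
\label{sec_rect}

When there are many more columns than rows, a moment estimate can take
the place of the bounds on submatrices. Let $t \geq 1$ be an integer, and
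let $A$ be an $m \times N$ sign matrix with $m \geq 2t$. We say that $A$
is ``$2t$-wise independent'' if in any $2t$ of its rows, each of the
$2^{2t}$ sign patterns appears in the same number of columns. The rows of
such a matrix are orthogonal, so (\ref{eq_forster}) gives
$\srank(A) \geq \sqrt{m}$, whatever the value of $t$.

\begin{lemma}
Let $A$ be a $2t$-wise independent $m \times N$ sign matrix with
$\srank(A) < m$, and let $W$ be its matrix of margins. Let $j$ be
distributed uniformly in $\{1,\ldots,N\}$. Then for any $a \in \RR^m$,
$$ \EE (a \cdot w_j)^2 \leq |a|^2 \qquad \text{and} \qquad
\EE (a \cdot w_j)^{2t} \leq (2t)^t |a|^{2t}. $$ \label{lem_moments}
\end{lemma}

\emph{Proof:} Consider the random vector $Z = \sum_{i} a_i A_{ij} u_i$.
Then $a \cdot w_j = Z \cdot v_j$, and hence $|a \cdot w_j| \leq |Z|$. For
an integer $1 \leq l \leq t$, expand $|Z|^{2l} = (Z \cdot Z)^l$ as a sum
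over the sequences $(i_1,\ldots,i_{2l})$. By independence, a term has zero
expectation unless every index appears in it an even number of times.
Each remaining term is at most $\prod_k |a_{i_k}|$ in absolute value,
because the $u_i$'s are unit vectors. The $2l$ places in such a sequence
can be split into pairs that carry equal indices, and there are
$1 \cdot 3 \cdots (2l-1)$ ways to split them into pairs. Thus
$$ \EE |Z|^{2l} \leq 1 \cdot 3 \cdots (2l-1) \, |a|^{2l}. $$
Take $l = 1$ and $l = t$. \hfill $\square$

\begin{theorem}
Let $t \geq 1$ and $m \geq 2t$ be integers. Then any $2t$-wise
independent sign matrix $A$ with $m$ rows satisfies
$$ \srank(A) \geq \frac{1}{\sqrt{2t}} \, m^{\frac{3t-2}{5t-3}}. $$
\label{thm_rect}
\end{theorem}

\emph{Proof:} We may assume that $r = \srank(A) < m$. Denote $D = m/r$.
Let $j$ and $k$ be independent, uniformly distributed columns, and
consider the positive random variable $Y = w_j \cdot w_k$.

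\medskip
The first bound in Lemma \ref{lem_moments}, applied to $a = \EE w_j$,
gives $|a|^2 = \EE (a \cdot w_j) \leq |a|$. Hence
$\EE Y = |\EE w_j|^2 \leq 1$. Next, condition on $k$ and apply the second
bound with $a = w_k$. Since $|w_k|^2 = D$, we obtain
$\EE Y^{2t} \leq (2tD)^t$. On the other hand, $\EE Y^2 \geq D^2 / r$ by
Lemma \ref{lem_margins}(c). H\"older's inequality now shows that
$$ \frac{D^2}{r} \leq \EE Y^2 \leq (\EE Y)^{\frac{2t-2}{2t-1}}
\left( \EE Y^{2t} \right)^{\frac{1}{2t-1}} \leq 2t \, D^{\frac{t}{2t-1}}. $$
Substituting $D = m/r$, we get $m^{3t-2} \leq (2t)^{2t-1} r^{5t-3}$. The
theorem follows, as $(2t-1)/(5t-3) \leq 1/2$. \hfill $\square$

\medskip
Suppose that $m + 1$ is a power of two and $m > 2t$. Alon, Babai and Itai
\cite{ABI} used BCH codes to construct a $2t$-wise independent sign
matrix with $m$ rows and $2(m+1)^t$ columns, in time polynomial in its
size. For $t = 2$ the sign-rank of this matrix is at least $m^{4/7}/2$,
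according to Theorem \ref{thm_rect}. Since
$$ \frac{3t-2}{5t-3} = \frac{3}{5} - \frac{1}{25t - 15}, $$
we also arrive at the following.

\begin{corollary}
For any $0 < \eps < 1$ there is an explicit family of sign matrices with
$m$ rows and at most $m^{C/\eps}$ columns whose sign-rank is at least
$m^{3/5 - \eps}$, for all sufficiently large $m$ of the form $2^k - 1$.
Here, $C > 0$ is a universal constant.
\end{corollary}

\end{document}
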